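# Non-rational cubical polytopes in every dimension $d\ge 4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge4$ we construct cubical $d$-polytopes that have no realization with rational coordinates. More generally, we encode any pseudoline arrangement in a cubical $(d-1)$-sphere that is polytopal over exactly those subfields of $\mathbb R$ over which the arrangement is realizable. Consequently, recognizing cubical $d$-polytopes is $\exists\mathbb R$-complete for each fixed $d\ge4$.

## 1. Introduction

A convex polytope is *cubical* if all its proper faces are combinatorial cubes. A combinatorial type is *realizable over* a field $K\subseteq\mathbb R$ if some convex polytope of that type has all its vertex coordinates in $K$.

Simple and simplicial polytopes are realizable over $\mathbb Q$, by perturbation. Ziegler [10] records as "a long-standing open problem" whether every cubical polytope has a rational realization, and asks in particular about dimension 4. We answer this in the negative.

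### Previous results

- All 3-polytopes are realizable over $\mathbb Q$, by Steinitz's theorem (see [10]).
- Perles found a non-rational 8-polytope [4, §5.5]. Mnëv [5] proved a universality theorem for polytopes of unbounded dimension. Richter-Gebert [6] proved one for 4-polytopes, which gives non-rational examples and $\exists\mathbb R$-completeness. None of these constructions gives cubical polytopes.
- Brehm constructed non-rational complexes of planar quadrilaterals in $\mathbb R^3$ (see [10]). They are not in convex position.
- Adiprasito and Ziegler [2] constructed arbitrarily large cubical 3-complexes in convex position whose realization spaces have dimension at most 96. These complexes form only part of the boundary of a 4-polytope.
- For cubical polytopes themselves, Schwartz and Ziegler [7] constructed 4-dimensional examples with prescribed dual surfaces. Adiprasito, Kalmanovich and Nevo [1] showed that the realization space of the cube is contractible.

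To my knowledge, no non-rational cubical polytope was known in any dimension.

### New results

An *arrangement* $\mathcal A$ consists of $n$ pseudolines in the projective plane, not all through one point [3, Ch. 6]. We lift them to closed curves $\gamma_1,\dots,\gamma_n$ on $S^2$. Vectors $z_1,\dots,z_n\in K^3$ *realize* $\mathcal A$ over $K$ if some homeomorphism of $S^2$ takes each $\gamma_i$ to the great circle $S^2\cap z_i^\perp$. A *cubical sphere* is a regular cell decomposition of a sphere into combinatorial cubes.

**Theorem A.** *Fix $d\ge4$. From an arrangement $\mathcal A$ one can compute in polynomial time a cubical $(d-1)$-sphere $S_d(\mathcal A)$ with the following property. For every field $K\subseteq\mathbb R$, the sphere $S_d(\mathcal A)$ is isomorphic to the boundary complex of a $d$-polytope with vertices in $K^d$ if and only if $\mathcal A$ is realizable over $K$.*

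**Corollary B.** *Fix $d\ge4$.*

1. *For every real algebraic number $\alpha$ there is a cubical $d$-polytope that is realizable over $K$ if and only if $\alpha\in K$. In particular, non-rational cubical $d$-polytopes exist.*
2. *Deciding whether a cubical complex is the boundary complex of a $d$-polytope is $\exists\mathbb R$-complete.*
3. *Every finite simplicial complex is homotopy equivalent to a retract of the realization space of a cubical $d$-polytope.*

By Steinitz's theorem, dimension 4 is the lowest in which non-rational examples can exist. In part 3 we obtain a retract and do not claim stable equivalence.

### Method and credit

Like Adiprasito and Ziegler [2], we work with cubical complexes in convex position. In our complexes, the planarity of the quadrilaterals forces further incidences, convex position excludes the degenerate alternatives, and the incidences propagate from layer to layer. As in [2], Lawrence extensions record points that lie outside the polytope. Following Richter-Gebert [6], we glue these extensions onto 3-dimensional cells, so the dimension does not grow.

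This produces a subdivision of a 3-polytope in which certain edges and quadrilaterals encode $\mathcal A$. The main new tool, Theorem 4, cuts everything else into cubes while keeping those edges and quadrilaterals. Its basic step is a one-sided version of the generalized Hexhoop of Schwartz and Ziegler [7], which goes back to a template of Yamakawa and Shimada. Their construction needs a mirror symmetry, whereas ours needs one unconstrained facet.

Every choice below is made from a nonempty relatively open subset of an affine space defined over the field of the input. Hence **all constructions can be carried out over that field**.

## 2. Regular subdivisions

A *lifting* of a polytope $R$ is a concave piecewise linear function on $R$. Its *cells* are its maximal domains of linearity and their faces. They form a *regular subdivision* of $R$. A lifting is *cubical* if its cells are combinatorial cubes.

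We also speak of liftings of polyhedral cones, meaning positively homogeneous ones. Liftings of $R$ correspond to liftings of the cone over $R$. Thus projective isomorphisms of polytopes transport liftings, preserving cells and zeros.

The first lemma is the standard patching lemma (see [7, §3]).

**Lemma 1.** *Let $f$ be a lifting, and let $g$ be a continuous function that restricts to a lifting on each cell of $f$. For all small $\varepsilon>0$, the function $f+\varepsilon g$ is a lifting whose cells are the cells of these restrictions.*

*Proof.* These cells form a subdivision, because the restrictions agree on common faces. It suffices to check that $f+\varepsilon g$ bends strictly concavely across each interior wall. At a wall inside a maximal cell of $f$, the function $g$ does so and $f$ is affine. At every other wall $f$ does so, and this persists for small $\varepsilon$. ∎

In particular, a lifting of one maximal cell that vanishes on the boundary of that cell can be extended by zero and patched in. For example, coning such a cell from an interior point preserves regularity.

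For $d=4$, the next lemma is the lifted prism of [7].

**Lemma 2.** *Let $\Sigma$ be a regular cubical subdivision of a 3-polytope $R$, and let $d\ge4$. Then $\partial(\Sigma\times[-1,1]^{d-3})$ is isomorphic to the boundary complex of a cubical $d$-polytope. It contains a copy of $\Sigma$.*

*Proof.* Let $f$ be a lifting for $\Sigma$, assume $0\in\operatorname{int}R$, and put $P=R\times[-1,1]^{d-3}$. Let $N$ be the gauge function of $P$. Let $\psi$ be the positively homogeneous function with $\psi(x,y)=f(x)$ for $(x,y)\in\partial P$.

Apply Lemma 1 to $-N$ and $\psi$. For small $\varepsilon$, the function $N-\varepsilon\psi$ is convex and positive away from $0$. Its domains of linearity are the cones over the cells of $\partial(\Sigma\times[-1,1]^{d-3})$. So $\{N-\varepsilon\psi\le1\}$ is the required polytope. The copy of $\Sigma$ is $\Sigma\times\{(1,\dots,1)\}$. ∎

## 3. Cubical completion

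**Lemma 3.** *Let $G$ be a facet of a 3-polytope $R$, and let $U$ be the union of the other facets. Let $\psi:U\to\mathbb R$ be continuous and restrict to a cubical lifting on each of those facets. Then $\psi$ extends to a cubical lifting of $R$.*

*If $D$ is the quadrangulation of the disc $U$ given by $\psi$, the resulting subdivision of $R$ is isomorphic to*
$$(D\times J)\cup(\partial D\times\square),$$
*where $J$ is a path formed by three sides of a square $\square$. The original disc is the copy of $D$ at one end of $J$.*

*Proof.* Choose a point $q$ beyond $G$ and beneath all other facets. Send the plane through $q$ parallel to $G$ to infinity. In suitable coordinates,
$$R=\{(u,z):u\in G,\ 0\le z\le g(u)\}.$$
Here $g$ is a lifting of the polygon $G$ that is positive in the interior. It vanishes on $\partial G$, because no facet of $R$ is vertical. Its 2-cells are the projections of the facets in $U$.

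Consider the 4-polytope
$$W=\{(u,x,y):\ u\in G,\ \ y\ge0,\ \ x+y\ge0,\ \ -g(u)\le x\le1+g(u),\ \ y\le1+g(u)\}.$$
Writing $g=g(u)$, its fibre over $u$ is the polygon with vertices $(0,0)$ and
$$b_0=(-g,g),\quad b_1=(-g,1+g),\quad b_2=(1+g,1+g),\quad b_3=(1+g,0).$$
Over $\partial G$ the fibre is the unit square. So the facets of $W$ are:

1. $W\cap\{x+y=0\}$, which we identify with $R$ by $(u,z)\mapsto(u,-z,z)$;
2. $W\cap\{y=0\}$;
3. the combinatorial prisms $\{(u,w):u\in\sigma,\ w\in[b_{j-1}(u),b_j(u)]\}$, for each 2-cell $\sigma$ of $g$ and $j=1,2,3$;
4. the cubes $e\times[0,1]^2$, for each edge $e$ of $G$.

Let $T$ be the union of the facets of types 3 and 4. It contains $U=\{(u,b_0(u)):u\in G\}$. Define
$$\tilde\psi(u,x,y)=\psi(u,g(u))\qquad\text{on }T.$$
This extends $\psi$ and is a lifting on each facet in $T$. Its 3-cells are prisms over the quadrilaterals of $D$ and products of the edges of $\partial D$ with a square. They form the complex in the statement.

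It remains to project $T$ onto $R$. Take $v=(u_0,-\delta,0)$ with $u_0\in\operatorname{int}G$ and $0<\delta<g(u_0)$. This point is beyond facet 1, on the hyperplane of facet 2, and strictly beneath every facet in $T$.

Pass to homogeneous coordinates, and let $\ell_\Phi\ge0$ be the inequality of a facet $\Phi\subseteq T$. For $r\in\operatorname{cone}R$ put
$$h(r)=\min_{\Phi\subseteq T}\frac{\ell_\Phi(r)}{\ell_\Phi(v)}.$$
Adding a positive multiple of $v$ decreases $x+y$ and preserves all other facet inequalities. Therefore
$$\operatorname{cone}W=\{r-tv:\ r\in\operatorname{cone}R,\ 0\le t\le h(r)\}.$$
Thus $h$ is a lifting, and $r\mapsto r-h(r)v$ is a homeomorphism from $\operatorname{cone}R$ to $\operatorname{cone}T$. It maps the maximal cells of $h$ linearly onto the cones over the facets in $T$. Over $U$ we have $h=0$, so the map is the identity there.

Pull back the homogenization of $\tilde\psi$ by this map and add a large multiple of $h$. By Lemma 1, this is the required extension. ∎

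Suppose the vertices of a subdivision are coloured black and white. An edge is *bicoloured* if its ends have different colours.

A *marked subdivision* is a regular subdivision $\Sigma$ of a 3-polytope, together with such a colouring and a set $C$ of quadrilateral 2-cells, subject to two conditions:

- every edge of every member of $C$ is bicoloured;
- no nonempty subset of $C$ is a 2-cycle modulo 2.

**Theorem 4.** *Every marked subdivision has a regular cubical refinement in which all bicoloured edges and all members of $C$ remain cells. The combinatorial type of the refinement can be computed in polynomial time from the combinatorial data alone.*

*Proof.* We construct a continuous function $\psi$ that is a cubical lifting on each cell of $\Sigma$. It will vanish on the vertices, on the bicoloured edges and on the members of $C$. Lemma 1 then gives the refinement.

*Edges.* Put $\psi=0$ on bicoloured edges. On every other edge put $\psi=\min(\lambda_1,\lambda_2)$, in barycentric coordinates.

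*A spanning tree.* Form a graph whose nodes are the 3-cells of $\Sigma$ and the exterior. Its edges are the 2-cells not in $C$. This graph is connected. Indeed, the 3-cells of a component missing the exterior would have as their boundary a nonzero 2-cycle modulo 2 supported in $C$.

Choose a spanning tree rooted at the exterior. The *exit* of a 3-cell is the facet leading to its parent. No exit belongs to $C$.

*2-cells that are not exits.* Put $\psi=0$ on the members of $C$. Cone each remaining 2-cell that is not an exit from a new black interior point, and apply the edge rule to the new edges.

On a monochromatic triangle, use
$$1-\max(\lambda_1,\lambda_2,\lambda_3).$$
This function has three quadrilateral cells.

Every other triangle has exactly one monochromatic edge, say $\lambda_3=0$. On it, use
$$\min\bigl(2\lambda_1,\ 2\lambda_2,\ \lambda_1+\lambda_3,\ \lambda_2+\lambda_3,\ \tfrac35\bigr).$$
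The minimum of the first four terms has four triangular cells, joining the barycentre to the four boundary segments. It equals $2/3$ at the barycentre and is at most $1/2$ on the boundary. Truncating at $3/5$ therefore gives five quadrilaterals.

Both formulas agree with the edge rule. Add a large multiple of the coning function, which vanishes on the boundary of the 2-cell. By Lemma 1 we obtain a cubical lifting of the 2-cell with the prescribed boundary values.

*3-cells and exits.* Process the 3-cells so that children precede parents. When a cell is reached, $\psi$ has been defined on all its facets except its exit. Apply Lemma 3 with $G$ equal to the exit. This completes the definition of $\psi$.

*Complexity.* Each step has a combinatorial description that does not depend on coordinates. Let $m$ be the size of the face poset of $\Sigma$, including its incidences. In Lemma 3, the exit receives one quadrilateral for each quadrilateral of $D$ and one for each edge of $\partial D$. Summing over a subtree shows that each exit receives $O(m)$ quadrilaterals. Hence there are $O(m^2)$ cubes in total. ∎

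## 4. Incidences forced by quadrilaterals

From now on, spans are taken in projective space. Edges are *coplanar* or *concurrent* if the lines they span are. Two edges of a polytope are *joined* if they are opposite sides of a quadrilateral face.

**Lemma 5.** *Let $Q$ be a convex polytope of any dimension.*

(a) *If a cycle in the graph of $Q$ lies in a plane $\Pi$, then it is the boundary of the polygon $Q\cap\Pi$. In particular, $\Pi$ contains no other vertex of $Q$.*

(b) *If edges $e,e'$ are both joined to each of three distinct edges $s_1,s_2,s_3$, then $e,e'$ are coplanar.*

(c) *If three pairwise disjoint edges are pairwise coplanar, and two of them are joined, then they are concurrent.*

*Proof.* A face of $Q$ contained in a flat $L$ is a face of $Q\cap L$. This gives (a).

For (b), suppose $e,e'$ span a 3-space $L$. The line of $s_j$ meets the two skew lines of $e$ and $e'$, so it lies in $L$. Then $e$ lies in three 2-faces of the 3-polytope $Q\cap L$, which is impossible.

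For (c), three pairwise coplanar lines are concurrent or lie in one plane. The second case is excluded by (a). ∎

The use of three copies in (b) resembles Brehm's argument in [10].

### Needles

Let $R$ be a 3-cell of a regular subdivision, and let $p\notin R$ be a point of projective 3-space. Work in an affine chart in which $R$ is bounded and $p$ is at infinity, and regard $p$ as a direction vector.

Choose a segment $s\subset\operatorname{int}R$ parallel to $p$. The polytope
$$\operatorname{conv}\bigl(R\times\{0\}\ \cup\ s\times\{1\}\bigr)$$
is a Lawrence extension of $R$ at $p$. Its upper boundary is the graph of a lifting that vanishes on $\partial R$. We call patching in this lifting *inserting the needle $s$ towards $p$*.

For a nonzero linear functional $c$, write $R^c$ and $s^c$ for the faces on which $c$ is maximal. The cells not contained in $\partial R$ or in $s$ are exactly
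$$\operatorname{conv}(R^c\cup s^c),\qquad c\ne0. \tag{1}$$
Indeed, the corresponding face is exposed by $c(x)+(\max_Rc-\max_sc)\,t$. The coefficient of $t$ is positive, so it is an upper face.

In particular, if $F$ is an edge or facet of $R$ parallel to $p$, then $\operatorname{conv}(F\cup s)$ is a cell. For an edge $e$ this cell is a quadrilateral, denoted $[e,s]$. Orient $e$ and $s$ in the direction $p$. The other two sides of $[e,s]$ then join head to head and tail to tail.

We insert needles only in the following situation:

> $(*)$ The cell $R$ has a facet $H$ with two edges $e,e'$ parallel to $p$. Every other facet of $R$ meets $H$ in an edge or is parallel to $p$.

In this situation the outcome is determined combinatorially. By (1), it depends only on the signs of $c(p)$ for the outer facet normals $c$ of $R$. For a facet meeting $H$ in an edge, this sign is zero at $e$ and $e'$. It is positive along one of the two remaining arcs of $\partial H$ and negative along the other.

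The new cell $\operatorname{conv}(H\cup s)$ again satisfies $(*)$, since all its other facets meet $H$ in edges. It has $s$ as an edge.

### Forcing coplanarity

A convex polytope $Q$ *carries* a marked subdivision if the vertices of the subdivision inject into those of $Q$, so that bicoloured edges become edges and members of $C$ become quadrilateral faces.

An *extension* of a marked subdivision is a marked subdivision obtained by subdividing 3-cells without subdividing their boundaries, keeping the old colours, and enlarging $C$. A polytope that carries an extension also carries the original.

**Lemma 6.** *Let $e,e'$ be disjoint bicoloured edges of a 2-cell $H$ of a marked subdivision. There is an extension such that $e,e'$ are coplanar in every polytope carrying it. It is given by a combinatorial rule that uses a bounded number of conings and needle insertions.*

*Proof.* Cone a 3-cell containing $H$ from a new black point, obtaining a pyramid over $H$. The lines of $e,e'$ meet in a point $p$ outside this pyramid.

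We will insert needles $s_1,s_2,\dots$ towards $p$. The first goes into the pyramid, and $s_{j+1}$ goes into $\operatorname{conv}(H\cup s_j)$. All the quadrilaterals $[e,s_j]$, $[e',s_j]$ and $[s_j,s_{j+1}]$ are then cells.

Each needle will be bicoloured. Orient $e$, $e'$ and the needles in the direction $p$, and define the *colour* of each to be the colour of its head. One of the quadrilaterals above has four bicoloured sides exactly when its two oriented sides have different colours.

*Case 1: $e,e'$ have the same colour.* Insert three needles of the other colour. Add the six quadrilaterals $[e,s_j]$ and $[e',s_j]$ to $C$. Lemma 5(b) gives the claim.

*Case 2: $e,e'$ have different colours.* Insert two needles, with colours alternating along $e,s_1,s_2,e'$. Add
$$[e,s_1],\quad[s_1,s_2],\quad[e',s_2]$$
to $C$. Then apply Case 1 to the pair $e,s_2$ in the cell $[e,s_2]$, and to the pair $e',s_1$ in the cell $[e',s_1]$.

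In a carrying polytope, Lemma 5(c) shows that $e,s_1,s_2$ are concurrent, and likewise $s_1,s_2,e'$. So the lines of $e$ and $e'$ both pass through the common point of the lines of $s_1$ and $s_2$.

In both cases, each quadrilateral added to $C$ has a head-to-head side that lies in no earlier member of $C$. Hence no 2-cycle modulo 2 is created. ∎

## 5. Construction of $S_d(\mathcal A)$

The curves $\gamma_i$ cut $S^2$ into a regular cell complex. Let $\Delta$ be its barycentric subdivision, and let $Y$ be the combinatorial type of simple 3-polytope dual to $\Delta$. The graph of $Y$ is bipartite, because adjacent triangles of $\Delta$ correspond to flags of opposite orientation.

Call an edge of $Y$ an *$i$-edge* if its dual edge lies on $\gamma_i$. The facets dual to the vertices on $\gamma_i$ form a closed *belt*, in which consecutive facets share an $i$-edge. Two kinds of facets alternate along the belt:

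- *crossing facets*, which are $4k$-gons dual to points where $k$ curves cross;
- *private facets*, which are quadrilaterals dual to midpoints of arcs and lie in no other belt.

Each facet of the belt has exactly two $i$-edges, and they are opposite.

**Lemma 7.** *Vectors $z_1,\dots,z_n\in K^3\setminus\{0\}$ realize $\mathcal A$ if and only if $Y$ has a realization over $K$ in which every $i$-edge is parallel to $z_i$, for all $i$.*

*Proof.* Suppose the $z_i$ realize $\mathcal A$. The normal fan of the zonotope $\sum_i[-z_i,z_i]$ is cut out by the planes $z_i^\perp$. Truncate all its vertices. Then truncate what remains of each original edge by a plane parallel to that edge. These operations subdivide the normal fan barycentrically, so the result has type $Y$. The normal cone of an $i$-edge lies in $z_i^\perp$, so the edge is parallel to $z_i$.

Conversely, the normal fan of such a realization cuts $S^2$ into a triangulation isomorphic to $\Delta$. The simple closed curve corresponding to $\gamma_i$ lies in the circle $S^2\cap z_i^\perp$, and therefore equals it. ∎

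We first describe the construction assuming that $\mathcal A$ is realized over $K$. Realize $Y$ as in Lemma 7, with $0$ in its interior.

**Step 0: layers.** Subdivide $(n+1)Y$ into $Y$ and the frusta
$$F_t=\operatorname{conv}\bigl(tF\cup(t+1)F\bigr),\qquad F\text{ a facet of }Y,\quad 1\le t\le n.$$
This subdivision $\Sigma_0$ is regular. A lifting is
$$f_0=-\sum_{t=1}^n\max(0,N_Y-t),$$
where $N_Y$ is the gauge function of $Y$.

The graph of $\Sigma_0$ is the product of the graph of $Y$ with a path, so it is bipartite. Colour it properly, and start with $C=\varnothing$. The copy of the graph of $Y$ on $t\,\partial Y$ is called *level $t$*.

**Step 1: concurrency.** For each $i$, select the following frusta:

- $F_1,\dots,F_n$, for every private facet $F$ of belt $i$;
- $F_i$, for every crossing facet $F$ of belt $i$.

No frustum is selected for two values of $i$.

Let $F_t$ be selected for $i$, and let $e,e'$ be the $i$-edges of $F$. Put
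$$e_1=te,\qquad e_2=te',\qquad e_3=(t+1)e',\qquad e_4=(t+1)e,$$
and orient these edges along $z_i$. The colours of their heads alternate, because $e,e'$ are opposite sides of a polygon whose number of sides is divisible by 4.

Insert a bicoloured needle $s$ into $F_t$ in the direction $z_i$, with head colour opposite to that of $e_1$ and $e_3$. Add $[e_1,s]$ and $[e_3,s]$ to $C$. Each has a new head-to-head side, so no 2-cycle is created. Then apply Lemma 6 to the pair $e_2,s$ in $[e_2,s]$ and to the pair $e_4,s$ in $[e_4,s]$. All these operations take place inside $F_t$.

**Step 2: planarity.** Every 2-cell of $\Sigma_0$ is still a cell. For each one, with vertices $v_1,\dots,v_m$ in cyclic order, apply Lemma 6 to the edges $v_jv_{j+1}$ and $v_{j+2}v_{j+3}$ for every $j$ modulo $m$. These edges are disjoint because $m\ge4$. Call the resulting marked subdivision $\Sigma_1$.

**Step 3: completion.** Let $\Sigma_2$ be the cubical refinement of $\Sigma_1$ given by Theorem 4, and put
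$$S_d(\mathcal A)=\partial\bigl(\Sigma_2\times[-1,1]^{d-3}\bigr).$$
By Lemma 2, this is the boundary complex of a cubical $d$-polytope over $K$.

**Arbitrary arrangements.** Every step above follows a rule that refers only to combinatorial data. Fix the remaining discrete choices, such as the 3-cell in Lemma 6 and the spanning tree in Theorem 4, by an ordering of the cells. The rules then define $S_d(\mathcal A)$ whether or not $\mathcal A$ is realizable. Each rule subdivides cells into balls, so $\Sigma_2$ is a cubical ball and $S_d(\mathcal A)$ is a cubical sphere.

There are $O(n^3)$ conings and needle insertions in Steps 1 and 2. Each acts on $Y$ or on a cell with $O(n)$ faces. Together with Theorem 4, this shows that $S_d(\mathcal A)$ is computable in polynomial time.

We have proved the "if" direction of Theorem A.

## 6. Recovering the arrangement

Let $Q$ be any polytope over $K$ with boundary complex $S_d(\mathcal A)$. Then $Q$ carries $\Sigma_1$. In particular, the graph of $\Sigma_0$ is a subgraph of the graph of $Q$. In this section, vertices, edges and levels refer to their positions in $Q$.

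**Claim 1.** *The boundary cycle of each 2-cell of $\Sigma_0$ is planar.*

By Step 2, any four consecutive vertices are coplanar. No three vertices of a convex polytope are collinear, so all these planes coincide.

Lemma 5(a) therefore applies to each of these cycles.

**Claim 2.** *For each $i$, the lines of all $i$-edges on all levels pass through one point $p_i$.*

Consider a frustum selected for $i$, with the notation of Step 1. The needle $s$ is coplanar with each $e_j$ and is joined to $e_1$ and $e_3$. By Claim 1, $e_j$ and $e_{j+1}$ are coplanar for $j=1,2,3$. So $e_j,e_{j+1},s$ are concurrent by Lemma 5(c). Consecutive triples share two distinct lines, so all four edges $e_j$ are concurrent.

For a private facet $F$, the quadruples of $F_t$ and $F_{t+1}$ share two edges. Hence the $i$-edges of $F$ on all levels have a common point. For a crossing facet $F$ of belt $i$, the quadruple of $F_i$ shares two edges with the family of each neighbouring private facet. The common points therefore agree around the whole belt.

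**Claim 3.** *Each level $t$ spans a 3-space $L_t$.*

By Lemma 5(a), the three edges of level $t$ at a vertex are not coplanar. The 3-space they span contains the planes of the three facet cycles through that vertex, and is spanned by any two of those planes. Adjacent vertices share two facet cycles, so they give the same 3-space. The claim follows by connectivity.

**Claim 4.** *The convex hull $Y'$ of level 1 is a realization of $Y$.*

Let $F$ be a facet of $Y$, and let $\Pi_F\subset L_1$ be the plane of its cycle on level 1. The vertices of $Y$ outside $F$ induce a connected graph, as is true for any facet of a polytope. None of the corresponding vertices of level 1 lies in $\Pi_F$.

No edge between two of them crosses $\Pi_F$. By Lemma 5(a), the crossing point would lie in the convex hull of the cycle of $F$. But an edge of $Q$ is disjoint from the convex hull of the other vertices of $Q$.

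So all these vertices lie on one side of $\Pi_F$, and the cycle of $F$ bounds a facet of $Y'$. Each edge of the facets so obtained lies in two of them. Since the facet adjacency graph of $Y'$ is connected, they are all the facets of $Y'$.

**Claim 5.** *The intersection $\Pi=L_1\cap L_2$ is a plane disjoint from $Y'$.*

First, $L_1\ne L_2$. Otherwise the graph of $\Sigma_0$ on levels 1 and 2 would be a subgraph of the graph of the 3-polytope $Q\cap L_1$, and hence planar. But it has a $K_5$ minor: take a $K_4$ minor in level 1 and contract level 2 to a vertex.

For an edge $e$ of $Y$, its copies $e^1,e^2$ on levels 1 and 2 are opposite sides of a planar convex quadrilateral. If the segment $e^1$ meets $L_2$, the plane of this quadrilateral lies in $L_2$, and so does $e^1$. By connectivity all of level 1 would then lie in $L_2$, contradicting $L_1\ne L_2$. Thus the graph of $Y'$ misses $L_2$.

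The lines of the three edges at a vertex of $Y'$ each meet $L_2$, because they meet the corresponding lines on level 2. The three intersection points differ from that vertex, and the three lines are not coplanar. So the points are not collinear, and $\Pi$ is a plane. It misses the connected graph of $Y'$, and therefore misses $Y'$.

**End of the proof of Theorem A.** Every $p_i$ lies in $L_1\cap L_2=\Pi$. The flats $L_1$ and $\Pi$ are defined over $K$. Choose projective coordinates on $L_1$, over $K$, in which $\Pi$ is the plane at infinity.

By Claims 4 and 5, $Y'$ becomes a convex realization of $Y$ in $K^3$. By Claim 2, its $i$-edges are parallel for each $i$. By Lemma 7, their directions realize $\mathcal A$ over $K$. ∎

## 7. Proof of Corollary B

**Part 1.** For rational $\alpha$, take the cube. Otherwise let $\mu$ be the minimal polynomial of $\alpha$, and choose rationals $a<\alpha<b$ such that $\alpha$ is the only root of $\mu$ in $[a,b]$.

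The classical von Staudt constructions encode addition and multiplication by incidences (see [3, Ch. 8] and [10]). They give a finite point configuration over $\mathbb Q(\alpha)$ that contains a projective frame and collinear points with coordinates $\infty,a,\alpha,b$. In every configuration with the same collinearities and the same frame, the points $\infty,a,b$ are unchanged and $\alpha$ is replaced by a root of $\mu$.

Let $\mathcal A$ be the dual line arrangement. It also records the cyclic order of $\infty,a,\alpha,b$. So in any realization of $\mathcal A$, normalized to the same frame, that root lies between $a$ and $b$ and equals $\alpha$. Thus $\mathcal A$ is realizable over $K$ exactly when $\alpha\in K$. Now apply Theorem A.

**Part 2.** Realizability of pseudoline arrangements over $\mathbb R$ is $\exists\mathbb R$-complete, by Mnëv [5] and Shor [9]. Theorem A is a polynomial-time reduction from this problem. Polytope realizability belongs to $\exists\mathbb R$ (see [8]).

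**Part 3.** Let $X(\mathcal A)$ be the space of real realizations of $\mathcal A$ modulo projective equivalence. By Mnëv's theorem [5], every finite simplicial complex is homotopy equivalent to some $X(\mathcal A)$, with $\mathcal A$ containing a projective frame. Let $X(S)$ be the space of convex realizations of $S_d(\mathcal A)$ modulo affine equivalence. Section 6 gives a continuous map
$$\rho:X(S)\to X(\mathcal A),\qquad Q\mapsto(p_1,\dots,p_n)\in\Pi^n.$$

To construct a section, fix the frame and represent the points of $X(\mathcal A)$ continuously by vectors $z_i$. Each geometric choice in Sections 2–5 is a choice of points, of a scalar, or of a linear functional defining a truncation, a chart or a height coordinate. At each stage the admissible choices form a nonempty convex set. This set is described by linear equations of constant rank and strict linear inequalities, with coefficients depending continuously on the earlier choices.

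Each choice can therefore be made continuously near any point of $X(\mathcal A)$, and then globally by a partition of unity. This gives a continuous map $\sigma:X(\mathcal A)\to X(S)$.

The lifting $f_0$ vanishes on $Y$, and every function patched in later vanishes at the vertices of $\Sigma_0$. So in the polytope produced by Lemma 2, we have $Y'=Y\times\{(1,\dots,1)\}$. The point $p_i$ is therefore the direction $z_i$. Hence $\rho\circ\sigma$ is the identity, and $X(\mathcal A)$ is a retract of $X(S)$. ∎
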